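# Tight Cycles and Trace-Bounded Homeomorphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Long, Narayanan and Yap proved universal lower bounds on the Turán exponents of trace-bounded $r$-graphs, and used them to find homeomorphs of simplicial complexes. These bounds decay super-exponentially in $r$. We show that for long tight cycles there is no decay at all: whenever $r$ divides $\ell$, an $n$-vertex $r$-graph with no tight cycle of length $\ell$ has $O(n^{r-1+1000r^3(\log \ell)/\ell})$ edges. This proves Conlon's conjectured hypergraph analogue of the Bondy–Simonovits theorem up to the factor $\log\ell$. More generally, $n^{r-1+\varepsilon}$ edges force every fixed tight subdivision whose paths have length at least $250r^2\varepsilon^{-1}\log(r/\varepsilon)$. We also show that every $k$-complex has a $2^k$-trace-bounded homeomorph. This improves on the value $(k+1)!$ of Long, Narayanan and Yap and is best possible.

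## 1 Introduction

The *tight cycle* $C^r_\ell$ is the $r$-uniform hypergraph (or *$r$-graph*) on $\ell$ cyclically ordered vertices whose edges are the sets of $r$ consecutive vertices. It is $r$-partite when $r$ divides $\ell$. Our main subject is the following question from degenerate Turán theory.

**Problem 1.1.** *For $\ell$ a large multiple of $r$, how many edges can an $n$-vertex $r$-graph have without containing $C^r_\ell$?*

Write $\mathrm{ex}(n,H)$ for the largest number of edges in an $H$-free $r$-graph on $n$ vertices. The *Turán exponent* $\alpha(H)$ is the supremum of all $\alpha$ with $\mathrm{ex}(n,H)=O(n^{r-\alpha})$. Extending a theorem of Conlon, Fox and Sudakov [2], Long, Narayanan and Yap [11] showed that $\alpha(H)\ge(5rd)^{1-r}$ for every $d$-trace-bounded $H$ (see Section 2 for the definition). They deduced that $n^{k+1-\lambda_k}$ facets force a homeomorph of any fixed $k$-complex, for some $\lambda_k\ge k^{-2k^2}$, and they asked for the true exponents in both results.

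Tight cycles are a basic test case for both questions. They are $r$-trace-bounded, and for even $\ell$ they triangulate the solid torus $S^1\times D^{r-2}$. The theorem of [11] gives $\alpha(C^r_\ell)\ge(5r^2)^{1-r}$, however large $\ell$ is, while the probabilistic deletion method gives $\alpha(C^r_\ell)\le 1-(r-1)/(\ell-1)$. For graphs, Bondy and Simonovits [1] proved that $\mathrm{ex}(n,C_\ell)=O(n^{1+2/\ell})$ for even $\ell$. Conlon (see [12, 14], and also Verstraëte [16]) conjectured that likewise $\mathrm{ex}(n,C^r_\ell)=O(n^{r-1+c_r/\ell})$ whenever $r$ divides $\ell$. We prove this up to a logarithm.

**Theorem 1.2.** *For all $r\ge2$ and all multiples $\ell\ge2r$ of $r$,*
$$\mathrm{ex}(n,C^r_\ell)=O\left(n^{\,r-1+1000r^3(\log\ell)/\ell}\right).$$
*In particular, $\alpha(C^r_\ell)\to1$ as $\ell\to\infty$ through multiples of $r$.*

As far as we are aware, even the last assertion was not known for any $r\ge3$. Sudakov and Tomon [14] showed that $n^{r-1+o(1)}$ edges force a tight cycle of *some* length. Letzter [10] improved this to $O(n^{r-1}\log^5n)$, and B. Janzer [7] showed that $O(n^{r-1})$ edges do not suffice. The cycles found in [10, 14] have length growing with $n$. Tomon [15] obtained bounded length for a more flexible notion of simplicial cycle, in which the order of replacing vertices is not prescribed. The difficulty with tight cycles is that this order is rigid: two tight paths with the same start and the same end do not form a tight cycle.

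Theorem 1.2 is a special case of a result about subdivisions. Let $J$ be a loopless directed multigraph in which each arc $a$ has a positive integer *length* $q_a$. Take disjoint ordered $r$-tuples $e_u$, one for each vertex $u$ of $J$, and make each of them an edge. For each arc $a=uv$, list $e_u$, then $(q_a-1)r$ new vertices, then $e_v$, and make every $r$ consecutive vertices of this list an edge. We call the resulting $r$-graph a *tight subdivision* of $J$.

**Theorem 1.3.** *Let $r\ge2$ and $0<\varepsilon\le1$, and let $H$ be an $r$-uniform tight subdivision in which every arc has length at least $250r^2\varepsilon^{-1}\log(r/\varepsilon)$. Then every $r$-graph on $n\ge n_0(H,\varepsilon)$ vertices with at least $n^{r-1+\varepsilon}$ edges contains a copy of $H$.*

For graphs, results of this kind go back to Kostochka and Pyber [9]; see [3, 8, 15] for subdivisions with prescribed lengths.

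Our proof borrows from two sources. From Tomon [15] we take the ideas of passing to a subgraph that is extremal for a power of its size and of exploring it through random sets of vertices. From Sudakov and Tomon [14] we take the observation that a set of edges reached by tight paths either grows or is almost entirely reached again. In a bounded number of steps, one can only expect to reach a polynomially small fraction of the edges, so the sets reached forwards and backwards need not meet. The main new step is to join them nevertheless. We build walks of low congestion that run in the wrong direction, and then show that tight paths can follow one of them.

Our last result concerns the geometric half of [11], where it is shown that every $k$-complex has a $(k+1)!$-trace-bounded subdivision. We determine the optimal value.

**Theorem 1.4.** *Every $k$-complex has a subdivision that is $(k+1)$-partite and $2^k$-trace-bounded. No homeomorph of the $k$-sphere is $(2^k-1)$-trace-bounded.*

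We do not remove the logarithm from Theorem 1.2. Nor do we determine the optimal universal exponents asked for in [11]; Theorem 1.4 does not by itself improve the lower bound on $\lambda_k$.

Section 2 fixes notation. In Section 3 we deduce Theorem 1.2 from Theorem 1.3 and prove Theorem 1.4. Section 4 contains the proof of Theorem 1.3, and Section 5 lists some open problems.

## 2 Preliminaries

Logarithms are natural. We identify an $r$-graph with its set of edges. All $k$-complexes are pure, and we identify each with the $(k+1)$-graph of its facets. An $r$-partite $r$-graph with classes $V_1,\dots,V_r$ is *$d$-trace-bounded* if, for each $2\le i\le r$, every vertex of $V_i$ lies in at most $d$ of the distinct sets $e\cap(V_1\cup\dots\cup V_i)$, where $e$ ranges over the edges.

Let $G$ be an $r$-partite $r$-graph with classes $X_1,\dots,X_r$. An *$i$-line* of $G$ is a maximal nonempty set of edges that agree outside $X_i$; we call $i$ its *colour*. Let $\delta(G)$ be the least size of a line. For $A\subset G$, let $\partial A$ be the family of $(r-1)$-sets contained in some edge of $A$, so that $|\partial A|$ is the number of lines meeting $A$. Distinct edges through a vertex of $X_i$ lie in distinct $i$-lines. Hence:

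> **(L)** $G$ has at most $|G|/\delta(G)$ lines of each colour, and each vertex lies in at most $|G|/\delta(G)$ edges.

The *colour* of an integer $s$ is the element of $\{1,\dots,r\}$ congruent to $s$ modulo $r$. An *$s$-step path from $e$ to $f$* is a sequence of distinct vertices $v_1,\dots,v_{s+r}$ such that

- each $v_j$ lies in the class indexed by the colour of $j$;
- any $r$ consecutive vertices form an edge;
- the first of these edges is $e$ and the last is $f$.

Thus step $s$ discards $v_s$ and moves within a line of the same colour as $s$. A *round* consists of $r$ consecutive steps, of colours $1,\dots,r$. The *interior* of the path is its set of vertices outside $e\cup f$. We say that $e$ is *$(s,M)$-linked* to $f$ if, for every set $Z$ of at most $M$ vertices, there is an $s$-step path from $e$ to $f$ whose interior avoids $Z$.

We need two standard facts. The first, from [4], follows by taking a random partition.

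**Proposition 2.1.** *Every $r$-graph has an $r$-partite subgraph containing at least an $r!/r^r$ fraction of its edges.* ∎

**Proposition 2.2.** *Every nonempty $r$-partite $r$-graph $A$ has a nonempty subgraph $A'$ with $\delta(A')\ge|A|/|\partial A|$.*

*Proof.* Repeatedly delete any line that currently has fewer than $|A|/|\partial A|$ edges. At most $|\partial A|$ lines are deleted, so some edge survives. ∎

## 3 Cycles and homeomorphs

*Proof of Theorem 1.2.* Put $\varepsilon=1000r^3(\log\ell)/\ell$. There is nothing to prove if $\varepsilon\ge1$, so assume that $\varepsilon<1$. Since $r/\varepsilon\le\ell$, we have
$$250r^2\varepsilon^{-1}\log(r/\varepsilon)\le \ell/(4r)\le\lfloor\ell/(2r)\rfloor .$$
Now $C^r_\ell$ is the tight subdivision of a directed cycle with two arcs, of lengths $\lfloor\ell/(2r)\rfloor$ and $\lceil\ell/(2r)\rceil$, so Theorem 1.3 applies. ∎

The subdivision used in [11] is the barycentric one. We also subdivide barycentrically, but we fix only one class of vertices at a time, and then subdivide again on the vertices that remain.

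*Proof of Theorem 1.4.* Given a $k$-complex $K_0$, we construct successive subdivisions $K_1,\dots,K_k$. The vertex set of $K_j$ is partitioned as $V_1\cup\dots\cup V_j\cup W_j$, where $W_0=V(K_0)$. For a face $\tau\subset W_j$ and $i\le j$, let $a_i(\tau)$ be the number of $v\in V_i$ for which $\tau\cup\{v\}$ is a face of $K_j$. We maintain two properties, both trivial for $j=0$.

1. Every facet of $K_j$ has exactly one vertex in each of $V_1,\dots,V_j$.
2. Every nonempty face $\tau\subset W_j$ satisfies $|\tau|-1+\sum_{i\le j}(a_i(\tau)-1)\le k$.

Given $K_j$ with $j<k$, put $V_{j+1}=W_j$. Let $W_{j+1}$ consist of a new vertex $w_\tau$ for each face $\tau\subset W_j$ with $|\tau|\ge2$. Each facet of $K_j$ is the join of a face $\sigma\subset V_1\cup\dots\cup V_j$ with a face $\rho\subset W_j$. We replace it by the join of $\sigma$ with the barycentric subdivision of $\rho$, using the $w_\tau$ as barycentres. These replacements agree on common faces, so they define a subdivision $K_{j+1}$, and it satisfies (1).

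A nonempty face inside $W_{j+1}$ has the form $\tau'=\{w_{\tau_1},\dots,w_{\tau_s}\}$ with $\tau_1\subsetneq\dots\subsetneq\tau_s$. We have $a_i(\tau')=a_i(\tau_s)$ for $i\le j$, and $a_{j+1}(\tau')=|\tau_1|$. Therefore
$$|\tau'|-1+\sum_{i\le j+1}(a_i(\tau')-1)\le (s-1)+(k-|\tau_s|+1)+(|\tau_1|-1)\le k,$$
which proves (2).

Put $V_{k+1}=W_k$. By (1), $K_k$ is $(k+1)$-partite. Let $v\in V_{j+1}=W_j$. The later subdivisions do not change the faces consisting of $v$ and vertices of $V_1\cup\dots\cup V_j$. So the degree of $v$ in the trace on $V_1\cup\dots\cup V_{j+1}$ is at most $\prod_{i\le j}a_i(\{v\})$, computed in $K_j$. Since $a\le2^{a-1}$ for every positive integer $a$, property (2) bounds this product by $2^k$.

For the second assertion, call a $j$-partite $j$-graph *even* if every $(j-1)$-set lies in an even number of its edges. A nonempty even $j$-graph has at least $2^j$ edges. Indeed, it uses at least two vertices of its last class, and for $j\ge2$ their links are nonempty even $(j-1)$-graphs, so we may use induction. A $(k+1)$-partite homeomorph of the $k$-sphere contains a nonzero $k$-cycle modulo $2$, that is, a nonempty even subgraph. Some vertex of its last class thus has degree at least $2^k$. ∎

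## 4 Tight subdivisions

Fix $r$, $\varepsilon$ and $H$ as in Theorem 1.3. We may assume that the underlying directed multigraph has at least one arc. Throughout, $n$ is sufficiently large, and implicit constants may depend on $r$, $\varepsilon$ and $H$. Put
$$\beta=\frac{\varepsilon}{2r},\qquad t=1+\left\lceil\frac4\beta\log\frac{40r}{\beta}\right\rceil,\qquad M=2v(H).$$
As $\log(80r^2/\varepsilon)\le8.4\log(r/\varepsilon)$, we have $t\le70(r/\varepsilon)\log(r/\varepsilon)$. Hence every arc has length at least $3rt\ge2(r+1)t$.

We first pass to a subgraph in which small sets of edges meet many lines.

**Lemma 4.1.** *Every $n$-vertex $r$-graph with at least $n^{r-1+\varepsilon}$ edges has a nonempty $r$-partite subgraph $G$ for which $N=|G|$ and $D=\delta(G)$ satisfy $D\ge n^{\varepsilon/3}N^\beta$ and*
$$|\partial A|\ge |A|^{1-\beta}N^\beta/D\quad\text{for all nonempty }A\subset G.\tag{4.1}$$

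*Proof.* By Propositions 2.1 and 2.2, there is an $r$-partite subgraph $G_0$ with $\delta(G_0)\ge(r!/r^r)n^\varepsilon$. Among its nonempty subgraphs, choose $G$ to maximise $\delta(G)/|G|^\beta$. Since $|G_0|^\beta\le n^{\varepsilon/2}$, we get $D/N^\beta\ge n^{\varepsilon/3}$. Given $A$, take $A'\subset A$ as in Proposition 2.2. By maximality,
$$|A|/|\partial A|\le\delta(A')\le D(|A'|/N)^\beta\le D(|A|/N)^\beta,$$
which is (4.1). ∎

We fix such a $G$, with classes $X_1,\dots,X_r$, and set
$$\theta=D^{-1/(20r)}.$$
The next lemma shows that $t$ rounds suffice to reach a $\theta$ fraction of the edges robustly. It applies to subgraphs of $G$, which will later allow us to avoid congested edges.

**Lemma 4.2.** *Let $G'\subset G$ satisfy $\delta(G')\ge D/(2r)$, and let $e\in G'$. Then, within $G'$, the edge $e$ is $(tr,M)$-linked to at least $\theta N$ edges, and at least $\theta N$ edges are $(tr,M)$-linked to $e$.*

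*Proof.* The second assertion follows from the first by reversing the order of the classes, so we prove the first. In this proof, all lines and paths are those of $G'$. Put
$$p=D^{-1/(4r)},\qquad K=D^{1/2},\qquad T=(t+1)r.$$
Let $U_1,\dots,U_r$ each be the whole vertex set. Let $U_{r+1},\dots,U_{tr}$ be independent random sets, each containing every vertex independently with probability $p$. Let $R_s$ be the set of edges $f$ for which there is an $s$-step path $v_1,\dots,v_{s+r}$ from $e$ to $f$ with $v_j\in U_j$ for all $j\le s$. Then $R_0=\{e\}$, and $R_{s-1}$ is independent of $U_s$.

If $s$ has colour $i$, call an $i$-line *active* at step $s$ if it contains an edge of $R_{s-1}$ whose vertex in $X_i$ belongs to $U_s$. A path witnessing this extends to every edge of the line whose vertex in $X_i$ is not already on the path. Hence:

> **(A)** All but at most $T$ edges of an active line lie in $R_s$. In particular, at least $D/(4r)$ of them do.

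We shall show that $R_{tr}$ is large by constructing a probability measure on it with small atoms. For a probability measure $\mu$ on $G'$, let $\|\mu\|$ be its largest atom, and let
$$\|\mu\|_i=\max_{x\in X_i}\mu(\{f:x\in f\}).$$
To *spread* a measure carried by active lines is to redistribute the mass of each such line uniformly over its edges in $R_s$. The following claim describes a single step.

**Claim 4.3.** *Let $r<s\le tr$, let $i$ be the colour of $s$, and condition on $U_1,\dots,U_{s-1}$. Let $\mu$ be a probability measure on $R_{s-1}$ with $\|\mu\|_i\le p^2$. With probability $1-o(1)$, one of the following holds.*

1. *There is a probability measure $\nu$ on $R_s$ with $\|\nu\|\le D^{-1/4}\|\mu\|$.*
2. *There are probability measures $\nu$ and $\nu'$ on $R_s$ with $\nu\le4\mu$ pointwise and $\|\nu'\|\le(8r/D)\max_\Lambda\mu(\Lambda)$, where $\Lambda$ ranges over the $i$-lines.*

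*Moreover, each of these measures $\pi$ satisfies $\|\pi\|_i=O(1/K)$, and $\|\pi\|_j\le4\|\mu\|_j/p$ for all $j\ne i$.*

*Proof.* Call an $i$-line $\Lambda$ *thick* if $\mu(\Lambda)\ge K\|\mu\|$, and *thin* otherwise.

Suppose first that the thin lines carry at least half of the mass. For $x\in X_i$, let $w(x)$ be the mass of the edges that contain $x$ and lie in thin lines. Then $1/2\le\sum_xw(x)\le1$ and $w(x)\le p^2$. So $\sum_{x\in U_s\cap X_i}w(x)$ has mean at least $p/2$ and variance at most $p^3$. By Chebyshev's inequality, it is at least $p/4$ with probability at least $1-16p$. In that event, the active thin lines carry mass at least $p/4$. Condition $\mu$ on these lines and spread it, to obtain $\nu$. By (A),
$$\|\nu\|\le\frac4p\cdot K\|\mu\|\cdot\frac{4r}{D}\le D^{-1/4}\|\mu\|,$$
so (1) holds.

Suppose instead that the thick lines carry at least half of the mass. A thick line contains at least $K$ edges of $R_{s-1}$, and their vertices in $X_i$ are distinct. It is therefore inactive with probability at most $(1-p)^K\le\exp(-D^{1/4})$. There are at most $n^r$ lines and $D\ge n^{\varepsilon/3}$, so with probability $1-o(1)$ all thick lines are active. By (A), the edges outside $R_s$ then carry at most a $T/K$ fraction of the mass of each thick line. Let $\nu$ be $\mu$ conditioned on the edges of $R_s$ in thick lines. Let $\nu'$ be obtained by conditioning $\mu$ on the thick lines and spreading. These satisfy (2).

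Under each measure constructed, every edge has conditional probability $O(1/K)$ given its $i$-line. A vertex of $X_i$ lies in at most one edge of each $i$-line, which gives the bound on $\|\pi\|_i$. Also, the mass of each $i$-line has grown by a factor of at most $4/p$. All edges of an $i$-line have the same vertex in $X_j$ for $j\ne i$, which gives the bound on $\|\pi\|_j$. ∎

In the first round, every line of the current colour that meets $R_{s-1}$ is active. Starting from the point mass at $e$ and spreading $r$ times, we obtain a probability measure on $R_r$ with $\|\cdot\|_i\le4r/D$ for every $i$.

Now suppose that we have a probability measure $\mu$ on $R_s$ at the start of a later round. Put $m=1/\|\mu\|$, so that $1\le m\le N$, and put $h=4rD(m/N)^\beta$. Call a line *heavy* if its mass exceeds $h/m$, and let $B$ be the set of edges all $r$ of whose lines are heavy. There are at most $m/h$ heavy lines of each colour, so $|\partial B|\le rm/h$. If $\mu(B)>1/2$, then $|B|>m/2$, and (4.1) gives
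$$|\partial B|\ge(m/2)(N/m)^\beta/D=2rm/h,$$
a contradiction. So there is a colour $i_0$ such that the $i_0$-lines that are not heavy carry mass at least $1/(2r)$. Condition $\mu$ on these lines. Now all atoms are $O(1/m)$, and all $i_0$-lines have mass $O(h/m)$.

We carry out the round by applying Claim 4.3 at each of its $r$ steps. We always continue with the measure $\nu$, with one exception: if alternative (2) holds at every step of the round up to and including the step of colour $i_0$, then at that step we continue with $\nu'$.

The hypothesis of the claim is always satisfied. After a step of colour $i$, we have $\|\cdot\|_i=O(1/K)$. Before the next step of that colour, there are $r-1$ other steps and one conditioning on an event of probability at least $1/(2r)$. So at that point
$$\|\cdot\|_i=O(p^{1-r}/K)=O\left(D^{-1/4-1/(4r)}\right)\le p^2.$$

Let $\mu'$ be the measure at the end of the round. A step in which we take $\nu$ multiplies the largest atom by at most $4$. If the exception occurs, then the $i_0$-lines still have mass $O(h/m)$ just before the step of colour $i_0$, so
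$$\|\mu'\|=O\big(h/(mD)\big)=O\big((m/N)^\beta/m\big).$$
If it does not occur, then alternative (1) holds at some step, and $\|\mu'\|=O(D^{-1/4}/m)$. Since $D\ge N^\beta$, in both cases we have $\|\mu'\|=O((m/N)^{\beta/4}/m)$. In other words,
$$N\|\mu'\|=O\left((N\|\mu\|)^{1-\beta/4}\right).\tag{4.2}$$

We apply (4.2) in each of the last $t-1$ rounds. With probability $1-o(1)$, this gives a probability measure $\mu^*$ on $R_{tr}$ with
$$N\|\mu^*\|=O\left(N^{(1-\beta/4)^{t-1}}\right)=O\left(D^{\beta^{-1}\exp(-\beta(t-1)/4)}\right)=O\left(D^{1/(40r)}\right),$$
by the choice of $t$. As $|R_{tr}|\ge1/\|\mu^*\|$, it follows that $\mathbb E|R_{tr}|\ge2\theta N$.

Finally, suppose that $e$ is not $(tr,M)$-linked to $f$. Then some fixed set of at most $M$ vertices meets the interior of every $tr$-step path from $e$ to $f$. If $f\in R_{tr}$, this set meets $U_{r+1}\cup\dots\cup U_{tr}$, which has probability at most $Mtrp$. Since $p=o(\theta)$, such edges contribute $o(\theta N)$ to $\mathbb E|R_{tr}|$. So $e$ is $(tr,M)$-linked to at least $\theta N$ edges. ∎

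A *walk* is a sequence of edges of $G$ in which any two consecutive edges lie in a common line. No condition is placed on the colours of these lines or on repeated vertices. The next lemma says that, outside a small exceptional set, tight paths can follow any walk.

**Lemma 4.4.** *For every $e\in G$, there is a set $Y_e$ of $O(N/D)$ edges with the following property. Suppose that $z_0,\dots,z_u$ is a walk avoiding $Y_e$, and that $e$ is $(tr,M)$-linked to $z_0$. Then $e$ is $(s,M-s)$-linked to $z_u$ whenever $(t+u)r\le s\le M$.*

*Proof.* For $tr\le s\le M$, let $A_s$ be the set of edges to which $e$ is $(s,M-s)$-linked. For $s<M$, let $Y_s$ be the set of $z\in A_s$ such that the line through $z$ with the colour of $s+1$ contains at most $M$ edges of $A_s$. Let $Y_e$ consist of all the sets $Y_s$ together with the edges that intersect $e$. By (L), $|Y_e|\le(M^2+r)N/D$.

Let $z\in A_s\setminus Y_e$ with $s<M$, let $i$ be the colour of $s+1$, and let $z'\notin Y_e$ lie in the $i$-line through $z$. We allow $z'=z$. We claim that $z'\in A_{s+1}$.

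Let $x$ be the vertex of $z'$ in $X_i$, and let $Z$ be a set of at most $M-s-1$ vertices. The line contains more than $M$ edges of $A_s$, so one of them, $z''$, has its vertex $x''\in X_i$ outside $Z\cup\{x\}$. Take an $s$-step path from $e$ to $z''$ whose interior avoids $Z\cup\{x\}$. The vertex $x$ lies neither in $e$ nor in $z''$, so it is not on this path. Appending $x$ gives an $(s+1)$-step path from $e$ to $z'$. Its interior is the old interior together with $x''$, and so avoids $Z$. This proves the claim.

Thus, at each step, we may either stay at the current edge of the walk or, if the colour is right, move to the next one. Every colour occurs once per round. Starting from $z_0\in A_{tr}$, we therefore get $z_j\in A_{(t+j)r}$ for each $j\le u$. We then stay at $z_u$ for the remaining steps. ∎

It remains to find walks that no small set of edges can block. Put $L=\lceil\theta N\rceil$. A *fan* consists of

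- an edge $e$, called its *centre*;
- a set $F$ of $L$ edges to which $e$ is $(tr,M)$-linked, with one chosen $tr$-step path from $e$ to each;
- a set $B$ of $L$ edges that are $(tr,M)$-linked to $e$, with one chosen $tr$-step path from each to $e$.

The *load* that a fan places on an edge $z$ is the number of its $2L$ chosen paths that use $z$, divided by $L$. Each load is at most $2$, the centre has load exactly $2$, and the loads sum to $2(tr+1)$.

**Lemma 4.5.** *There are $m=\lfloor N/(4(tr+1))\rfloor$ fans with distinct centres that together place a load of at most $3$ on each edge.*

*Proof.* We choose the fans one at a time. While fewer than $m$ have been chosen, at most $N/2$ edges have total load at least $1$. By (L) and Proposition 2.2, the other edges contain a nonempty subgraph $G'$ with
$$\delta(G')\ge\frac{N/2}{rN/D}=\frac D{2r}.$$
Lemma 4.2 provides a fan inside $G'$, which we add. Total loads remain at most $3$, and no centre is used twice. ∎

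We can now embed $H$.

*Proof of Theorem 1.3.* Take the fans given by Lemma 4.5, and write $e_i,F_i,B_i$ for the centre and the two sets of the $i$th fan, where $1\le i\le m$. Note that $m=\Theta(N)$.

We first select the fans whose centres will be the branch edges, using dependent random choice (see [6]). For edges $f$ and $b$, let $w(f,b)$ be the number of $i$ with $f\in F_i$ and $b\in B_i$. By the Cauchy–Schwarz inequality,
$$\sum_{i,k}|F_i\cap F_k|\,|B_i\cap B_k|=\sum_{f,b}w(f,b)^2\ge\frac{(mL^2)^2}{N^2}\ge\theta^4m^2N^2 .$$
Put $\rho=\theta^4/2$. Say that $i$ and $k$, possibly equal, are *adjacent* if $|F_i\cap F_k|\,|B_i\cap B_k|\ge\rho N^2$. Each term of the sum is at most $N^2$, so at least $\rho m^2$ ordered pairs are adjacent. For an adjacent pair, both intersections have size at least $\rho N$.

Call an ordered pair $(i,j)$ *bad* if $e_i\cap e_j\ne\emptyset$, or if $i$ and $j$ have fewer than $\rho^3m$ common neighbours. Let $S$ be the neighbourhood of a uniformly random index. Then $\mathbb E|S|^2\ge\rho^2m^2$. By (L) and the distinctness of the centres, the expected number of bad pairs in $S\times S$ is at most
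$$\rho^3m^2+rmN/D=o(\rho^2m^2).$$
Let $g$ be the number of vertices of the directed multigraph underlying $H$. For some choice of $S$, fewer than $|S|^2/g^2$ pairs in $S\times S$ are bad. Sampling $g$ elements of $S$ independently, we find a set $I$ of $g$ indices, no two distinct members of which form a bad pair. In particular, the centres $e_i$ with $i\in I$ are pairwise disjoint.

**Claim 4.6.** *Let $i,j\in I$ be distinct, let $q$ be the length of an arc of $H$, and let $Z\supset e_i\cup e_j$ be a set of at most $v(H)$ vertices. Then there is a $qr$-step path from $e_i$ to $e_j$ whose interior avoids $Z$.*

*Proof.* Consider the triples $(k,f,b)$ in which $k$ is a common neighbour of $i$ and $j$, $f\in F_i\cap F_k$, and $b\in B_j\cap B_k$. Each triple gives a walk of $2tr$ steps from $f$ to $b$: go backwards along the chosen path of the $k$th fan from $f$ to $e_k$, and then backwards along its chosen path from $e_k$ to $b$. Give each triple weight $1/L^2$. The total weight is at least
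$$\rho^3m\cdot(\rho N)^2/L^2\ge\rho^5m=\Omega\left(ND^{-1/r}\right).$$
For fixed $k$, the weight of the triples whose walk uses an edge $z$ is at most the load that the $k$th fan places on $z$. So the triples whose walk uses $z$ have total weight at most $3$.

Let $Y$ consist of the set $Y_{e_i}$ from Lemma 4.4 and all edges that meet $Z$. By (L), $|Y|=O(N/D)$. As $r\ge2$, this is $o(ND^{-1/r})$, so one of our walks avoids $Y$. It starts at an edge of $F_i$ and ends at an edge $b\in B_j$ that is disjoint from $Z$.

Put $s=(q-t)r$. Since $q\ge2(r+1)t$, we have $s\ge(t+2tr)r$. We also have $s+r\le v(H)$, so $M-s\ge|Z|$. By Lemma 4.4, there is an $s$-step path $P$ from $e_i$ to $b$ whose interior avoids $Z$. Since $b$ is $(tr,M)$-linked to $e_j$ and $|Z\cup V(P)|\le M$, there is a $tr$-step path $Q$ from $b$ to $e_j$ whose interior avoids $Z\cup V(P)$.

The paths $P$ and $Q$ have only the vertices of $b$ in common. They list these vertices in the same order, because $r$ divides $s$. Their concatenation is the required path. ∎

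Map the branch edges of $H$ to the centres $e_i$ with $i\in I$, each ordered by the classes $X_1,\dots,X_r$. Then embed the arcs one at a time using Claim 4.6, taking $Z$ to be the set of all vertices used so far. This produces a copy of $H$ in $G$. ∎

## 5 Conclusion

The most immediate problem is to remove the logarithm from Theorem 1.2, and so settle Conlon's conjecture in full. It enters only through (4.2). The quantity $\log(N\|\mu\|)$ shrinks by a factor $1-\beta/4$ in each round, and we must bring it down from about $\beta^{-1}\log D$ to a small multiple of $\log D$. To avoid this loss, one would want to close the cycle while the sets reached are still much smaller than $N/D$. This would need a version of Lemma 4.4 whose exceptional set is small compared with the collection of walks being followed, rather than with all of $G$.

For homeomorphs, let $\alpha_{r,d}$ be the infimum of $\alpha(H)$ over all $d$-trace-bounded $r$-partite $r$-graphs $H$. By Theorem 1.4, any $\lambda_k<\alpha_{k+1,2^k}$ is a valid universal exponent in dimension $k$, and the value $2^k$ cannot be lowered. A bound of the form $\alpha_{r,d}\ge C^{-r}/d$ would therefore give $\lambda_k\ge2^{-O(k)}$. This would agree in order with the conditional upper bound $(k+1)/(2^{k+1}-2)$ of Newman and Pavelka [13]. However, we do not know whether $\alpha_{3,d}$ has order $1/d$, order $1/d^2$, or something in between; see [5] for related bounds in terms of skeletal degeneracy.
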